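# Combable one-relator groups that are not automatic, and the classification of automatic tubular groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gardam and Woodhouse found one-relator groups without unbalanced Baumslag–Solitar subgroups that fail to be automatic because their Dehn functions are superquadratic. We give such groups that have quadratic Dehn function, and even a synchronous combing by quasi-geodesics, yet are not quasi-isometric to any automatic group. More generally, we prove that a tubular group is automatic if and only if its vertex groups carry compatible strictly convex norms, and has a quasi-geodesic combing if and only if they carry compatible norms. This determines exactly which Gardam–Woodhouse groups are automatic. It also shows that every CAT(0) tubular group, including Wise's non-Hopfian group, is automatic.

## 1. Introduction

For positive integers $p,q$ let

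$$R_{p,q}=\langle x,y,t\mid x^2=y^2,\ t^{-1}x^{2q}t=x^{2p-1}y\rangle .$$

Eliminating $y$ gives a one-relator presentation. Gardam and Woodhouse [GW] showed that $R_{p,q}$ contains the Brady–Bridson group [BB]

$$G_{p,q}=\langle a,b,s,t\mid [a,b],\ s^{-1}a^qs=a^pb,\ t^{-1}a^qt=a^pb^{-1}\rangle$$

with index two. Their main theorem says that for $p>q$ the Dehn function of $R_{p,q}$ is $n^{2\log_2(2p/q)}$. Consequently $R_{p,q}$ is neither automatic nor CAT(0), although it contains no $BS(m,n)$ with $m\ne\pm n$.

A *quasi-geodesic combing* of a finitely generated group $G$ is a family of paths $\sigma_g$ from $1$ to $g$, one for each $g\in G$, that are uniform quasi-geodesics until they stop at $g$ and satisfy

$$d(\sigma_g(t),\sigma_h(t))\le Kd(g,h)+K\qquad(g,h\in G,\ t\ge0)$$

for some $K$. Automatic groups have such combings. Having one is a quasi-isometry invariant and implies a quadratic isoperimetric inequality [ECHLPT].

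### Previous results

- Myasnikov, Ushakov and Won [MUW, Problem 1.4] asked whether one-relator groups with quadratic Dehn function are automatic. The examples of [GW] do not answer this. Neither does the recent non-automatic example in [Com], which is also detected by its Dehn function.
- Bridson and Reeves announced that Gersten's group $G_{1,1}$ [Ge] is not automatic. As noted in [GW], this would answer the question negatively. I know of no published proof and have not seen their argument.
- Bridson [Br] constructed synchronously combable groups that are not automatic. They have cubic Dehn function, so they have no quasi-geodesic combing.
- Wise's non-Hopfian CAT(0) group $\langle a,b,s,t\mid [a,b],\ a^s=b^t=(ab)^2\rangle$ was claimed to be automatic in [Wi]. Elder [E1] records that the proof is incorrect and the question unresolved; see also [E2].
- A group is *tubular* if it is the fundamental group of a finite graph of groups with vertex groups $\mathbb Z^2$ and edge groups $\mathbb Z$. Munro and Petyt [MP] proved that a tubular group contains a distorted element if and only if its Dehn function is superquadratic.

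### New results

**Theorem A.** *Let $p,q$ be positive integers.*

1. *The one-relator group $R_{p,p}$ has a quasi-geodesic combing and Dehn function $\simeq n^2$. It is free-by-cyclic and contains no $BS(m,n)$ with $m\neq\pm n$. It is not CAT(0), and it is not quasi-isometric to any automatic group.*
2. *The group $R_{p,q}$ is automatic if and only if $p<q$. It has a quasi-geodesic combing if and only if $p\le q$.*

This strengthens the non-automaticity conclusion of [GW]; we do not enlarge their set of superquadratic exponents. The exponent $2$ is optimal, because groups with subquadratic Dehn function are hyperbolic and hence automatic. To my knowledge, these are the first groups of any kind shown to have a quasi-geodesic combing but no automatic structure.

To state the general result, fix a tubular group $G$ with underlying finite connected graph $\Gamma$. An oriented edge $e$ has origin $e^-$, terminus $e^+$ and reverse $\bar e$. Write the vertex groups $A_v\cong\mathbb Z^2$ additively and put $V_v=A_v\otimes\mathbb R$. The edge $e$ identifies a nonzero vector $z_e\in A_{e^-}$ with $z_{\bar e}\in A_{e^+}$. Norms or seminorms on the spaces $V_v$ are *compatible* if $\|z_e\|=\|z_{\bar e}\|$ for every $e$. A norm is *strictly convex* if its unit sphere contains no nontrivial segment.

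**Theorem B.** *Let $G$ be a tubular group.*

1. *The following are equivalent: $G$ is automatic; $G$ is quasi-isometric to an automatic group; there are compatible strictly convex norms.*
2. *The following are equivalent: $G$ has a quasi-geodesic combing; $G$ satisfies a quadratic isoperimetric inequality; there are compatible norms.*

**Corollary C.** *Every CAT(0) tubular group is automatic. In particular, Wise's group is automatic. Among tubular groups, automaticity is a quasi-isometry invariant and is decidable from the graph of groups.*

Non-automaticity of $G_{1,1}$ is the statement announced by Bridson and Reeves, and the assertions in Theorem A(1) about Dehn functions, subgroups and CAT(0) geometry were known or are routine. What is new is the general obstruction, valid up to quasi-isometry (Section 3), the automatic structures (Section 4), and the combings (Section 5).

## 2. The model space

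Suppose compatible norms are given. Take the normed tori $V_v/A_v$. For each pair $\{e,\bar e\}$, attach a Euclidean cylinder of height $1$ and circumference $\|z_e\|$ along straight loops representing $z_e$ and $z_{\bar e}$. Let $X$ be the universal cover with its length metric $d$. It is a proper geodesic space quasi-isometric to $G$.

The space $X$ is a union of *planes* and *strips*, arranged according to the Bass–Serre tree. A plane of type $v$ is an affine space over $V_v$. The sides of the strips are *attaching lines*, and the unit segments crossing strips perpendicularly are *rungs*. For a plane $P$, the frontier of each component of $X\setminus P$ is a single attaching line. Fix a base point $o$ in a plane.

For each attaching line $L$ in a plane $P$, the Hahn–Banach theorem gives an affine $1$-Lipschitz projection $\pi_L:P\to L$. Given $P$, define $r_P:X\to P$ by moving towards $P$ in the tree: project each plane to the attaching line leading towards $P$, and each strip to its side nearer $P$. This is a $1$-Lipschitz retraction. Hence $d$ restricts to the norm metric on every plane.

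We use two elementary facts. If $r$ is a $1$-Lipschitz retraction onto a set $Y$, then

$$d(x,r(x))\le 2d(x,Y).\tag{1}$$

Attaching lines have only finitely many directions. So there is $B\ge2$ such that, whenever non-parallel attaching lines $L,M$ in a plane meet at $c$,

$$d(u,c),\ d(w,c)\le B\,d(u,w)\qquad(u\in M,\ w\in L).\tag{2}$$

## 3. An automatic structure produces strictly convex norms

**Proposition 3.1.** *If $G$ has compatible norms and is quasi-isometric to an automatic group, then it has compatible strictly convex norms.*

The proof maximises the slope of certain Lipschitz maps to the Euclidean plane. This device is borrowed from proofs that diamond-like spaces have no bi-Lipschitz embedding in Euclidean space, as in [La].

**Lemma 3.2.** *There are a constant $K\ge1$, a function $\ell:X\to[0,\infty)$ and maps $\sigma_x:[0,\infty)\to X$, for $x\in X$, with the following properties.*

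- (C1) $d(\sigma_x(s),\sigma_y(t))\le K(d(x,y)+|s-t|+1)$ *and* $|\ell(x)-\ell(y)|\le K(d(x,y)+1)$.
- (C2) $d(\sigma_x(0),o)\le K$ *and* $d(\sigma_x(\ell(x)),x)\le K$.
- (C3) *If $0\le s\le t\le\ell(x)$ and $y=\sigma_x(t)$, then $|\ell(y)-t|\le K$ and $d(\sigma_y(s),\sigma_x(s))\le K$.*

*Proof.* Such data can be transported by a quasi-isometry and its quasi-inverse, at the cost of increasing $K$. So it suffices to find them in an automatic group.

Take an automatic structure with unique representatives [ECHLPT, Theorem 2.5.1]. Let $\ell(x)$ be the length of the word for $x$, and let $\sigma_x(t)$ be the element represented by its prefix of length $\min(\lfloor t\rfloor,\ell(x))$. Then (C2) is clear. Property (C1) follows from the fellow traveller property and the bounded length difference lemma [ECHLPT, §2.3].

A prefix of an accepted word can be completed to an accepted word by adding boundedly many letters. Thus, in (C3), $y$ is at bounded distance from an element $y'$ such that $|\ell(y')-t|$ is bounded and $\sigma_{y'}(s)=\sigma_x(s)$. Now apply (C1) to $y$ and $y'$. ∎

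By (C1) and (C2), $\ell(x)+1$ is comparable to $d(o,x)+1$.

### Blow-ups

Fix a vertex $v$. An *admissible sequence* consists of points $x_k$ in planes $P_k$ of type $v$, points $c_k\in X$, and numbers $\tau_k\ge0$ and $N_k>0$, such that

$$N_k\to\infty,\qquad \frac{\ell(x_k)-\tau_k}{N_k}\to\infty .$$

Define $F_k:X\to\mathbb R^2$ and $\Phi_k:V_v\to\mathbb R^2$ by

$$F_k(x)=\big(d(\sigma_x(\tau_k),c_k),\ \ell(x)\big),\qquad \Phi_k(u)=\frac{F_k(x_k+N_ku)-F_k(x_k)}{N_k}.$$

Between $u$ and $u'$, each coordinate of $\Phi_k$ changes by at most $K\|u-u'\|+K/N_k$. So a subsequence converges locally uniformly to a map $\Phi$ with $K$-Lipschitz coordinates and $\Phi(0)=0$.

Let $\mathcal B_v$ be the set of all such limits. It is nonempty. A diagonal argument shows that it is closed under locally uniform limits, so it is compact. Replacing $(x_k,N_k)$ by $(x_k+N_ku_0,\lambda N_k)$ shows that it is invariant under

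$$\Phi\longmapsto \lambda^{-1}\big(\Phi(u_0+\lambda\,\cdot\,)-\Phi(u_0)\big)\qquad(u_0\in V_v,\ \lambda>0).\tag{3}$$

For $0\le\varepsilon\le1$ put

$$|(\alpha,\beta)|_\varepsilon=\sqrt{\alpha^2+\varepsilon^2\beta^2},\qquad \nu_{v,\varepsilon}(u)=\max_{\Phi\in\mathcal B_v}|\Phi(u)|_\varepsilon .$$

By (3), $\nu_{v,\varepsilon}$ is positively homogeneous and

$$|\Phi(u)-\Phi(u')|_\varepsilon\le\nu_{v,\varepsilon}(u-u')\qquad(\Phi\in\mathcal B_v).\tag{4}$$

It follows that $\nu_{v,\varepsilon}$ is a seminorm. It is at most $2K\|\cdot\|$.

For each $\varepsilon$ these seminorms are compatible. Indeed, take an admissible sequence of type $e^-$ with limit $\Phi$. Each $x_k$ is at bounded distance from a strip of type $e$. Crossing that strip gives a point $x_k'$ in a plane of type $e^+$ such that $d(x_k+sz_e,\,x'_k+sz_{\bar e})$ is bounded independently of $k$ and $s\in\mathbb R$. Replacing $x_k$ by $x_k'$ and passing to a subsequence gives $\Phi'\in\mathcal B_{e^+}$ with $\Phi'(z_{\bar e})=\Phi(z_e)$. The same argument applies to $\bar e$.

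**Lemma 3.3.** *The seminorm $\nu_{v,0}$ is not identically zero.*

*Proof.* Suppose it is, and fix a plane $P$ of type $v$. For every $\eta>0$ there is then $N\geq1$ such that, for all $x,y\in P$ and $\tau\ge0$,

$$d(x,y)\le N\ \text{ and }\ \ell(x)\ge\tau+N^2\quad\Longrightarrow\quad d(\sigma_x(\tau),\sigma_y(\tau))\le\eta N.\tag{5}$$

Otherwise, counterexamples with $N_k=k$ and $c_k=\sigma_{x_k}(\tau_k)$ would give an element of $\mathcal B_v$ whose first coordinate is at least $\eta$ somewhere in the unit ball.

Fix $x_0\in P$ and $C\ge1$ such that $d(x,x_0)/C-C\le\ell(x)\le Cd(x,x_0)+C$ for all $x$. Given $\eta$, take $N$ as in (5) and let $\tau$ be large. In this proof, $O(1)$ may depend on $N$ but not on $\tau$.

We have $\ell\ge\tau+N^2$ on the circle $S\subset P$ of radius $2C\tau$ about $x_0$, and $\ell<\tau$ on the $N$-ball about $x_0$. From two antipodal points of $S$, walk radially inwards in steps of length $N$. Stop at the first points $x,y$ where $\ell<\tau+N^2$. Then $\ell(x)$ and $\ell(y)$ equal $\tau+O(1)$. Hence $\sigma_x(\tau)$ and $\sigma_y(\tau)$ lie within $O(1)$ of $x$ and $y$ respectively, and

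$$d(x,y)=d(x,x_0)+d(x_0,y)\ge2\tau/C-O(1).$$

The two radial walks and half of $S$ join $x$ to $y$ in at most $C'\tau/N$ steps, to each of which (5) applies. Here $C'$ depends only on $C$ and the norm. Therefore $2\tau/C\le C'\eta\tau+O(1)$. This is false for large $\tau$ if $\eta<1/(CC')$. ∎

**Lemma 3.4.** *Let $\Phi=(\varphi,\psi)\in\mathcal B_v$. Every nonempty open set $U\subset V_v$ contains points $u,u'$ with $\varphi(u)=\varphi(u')$ and $\psi(u)\ne\psi(u')$.*

*Proof.* By (3) we may assume that $U$ contains the ball of radius $3K$ about $0$. Take an admissible sequence with limit $\Phi$. We pass to subsequences freely. By (C3),

$$F_k(\sigma_x(s))=F_k(x)-(0,\ \ell(x)-s)+O(1)\qquad(\tau_k\le s\le\ell(x)).\tag{6}$$

Put $t_k=\ell(x_k)-N_k$, which is at least $\tau_k$ for large $k$, and put $y_k=\sigma_{x_k}(t_k)$. Then $d(x_k,y_k)\le KN_k+2K$. We may assume that $d(y_k,P_k)/N_k$ converges to some $\delta\ge0$.

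Suppose $\delta=0$. Write a point of $P_k$ nearest to $y_k$ as $x_k+N_ku_k$. We may assume $u_k\to u$ with $\|u\|\le K$. By (6) and (C1), $\Phi(u)=(0,-1)$. So $u$ and $0$ are the required points.

Suppose $\delta>0$. Let $Y_k$ be the component of $X\setminus P_k$ containing $y_k$, and let $L_k$ be its frontier. Put $\rho=\min(\delta,1)/(4K)$. Choose $x'_k\in P_k$ with

$$d(x_k,x_k')=\rho N_k,\qquad d(x'_k,L_k)\ge\rho N_k .$$

This is possible because distance to a line in a normed plane is the absolute value of an affine function whose linear part has norm one. For large $k$, (C1) gives

$$0\le\ell(x_k')-t_k\le2N_k,\qquad d(\sigma_{x'_k}(t_k),y_k)\le\delta N_k/4+K<d(y_k,P_k).$$

Thus $\sigma_{x_k'}(t_k)\in Y_k$. Every path from $Y_k$ to $x'_k$ meets $L_k$. Interpolating $\sigma_{x_k'}$ by short geodesics, we find $s_k\in[t_k,\ell(x_k')]$ and $x_k''\in L_k$ with $d(x_k'',\sigma_{x_k'}(s_k))=O(1)$. Then

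$$\rho N_k\le d(x_k',x_k'')\le K(\ell(x_k')-s_k)+O(1)\le2KN_k+O(1).$$

Let $u$ and $u'$ be limits of $(x_k'-x_k)/N_k$ and $(x_k''-x_k)/N_k$. Both lie in $U$. By (6), $\varphi(u)=\varphi(u')$ and $\psi(u)-\psi(u')\ge\rho/K$. ∎

*Proof of Proposition 3.1.* The norms

$$\nu_v=\|\cdot\|+\sum_{m\ge1}2^{-m}\nu_{v,1/m}$$

are compatible. Suppose some $\nu_v$ is not strictly convex. Then it is additive on a cone with nonempty interior. By Lemma 3.3, $\nu_{v,0}$ vanishes on at most a line. So the cone contains independent vectors $u_1,u_2$ whose sum $u$ satisfies $\nu_{v,0}(u)>0$. Every summand of $\nu_v$ is subadditive, so

$$\nu_{v,\varepsilon}(u)=\nu_{v,\varepsilon}(u_1)+\nu_{v,\varepsilon}(u_2)\qquad\text{for every }\varepsilon=1/m .$$

Choose such an $\varepsilon$ with $\varepsilon K\|u\|<\nu_{v,0}(u)$. Choose $\Phi=(\varphi,\psi)\in\mathcal B_v$ with $|\Phi(u)|_\varepsilon=\nu_{v,\varepsilon}(u)$. Then $\varphi(u)\ne0$, since otherwise $\nu_{v,0}(u)\le\nu_{v,\varepsilon}(u)\le\varepsilon K\|u\|$.

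For $w=su_1+tu_2$ with $s,t\in[0,1]$, inequality (4) gives

$$|\Phi(w)|_\varepsilon+|\Phi(u)-\Phi(w)|_\varepsilon\le\nu_{v,\varepsilon}(w)+\nu_{v,\varepsilon}(u-w)\le\nu_{v,\varepsilon}(u_1)+\nu_{v,\varepsilon}(u_2)=|\Phi(u)|_\varepsilon .$$

The norm $|\cdot|_\varepsilon$ is Euclidean, so $\Phi$ maps this whole parallelogram into the segment $[0,\Phi(u)]$. On that segment the first coordinate determines the second. This contradicts Lemma 3.4. ∎

## 4. Strictly convex norms produce an automatic structure

**Proposition 4.1.** *If $G$ has compatible strictly convex norms, then $G$ is automatic.*

We use normal forms for graphs of groups, as in [BGSS]. Right multiplication creates a carry that may travel arbitrarily far to the left. Strict convexity lets us pad the syllables so that a syllable does not change length when a carry passes through it. In this section, "bounded" means bounded in terms of $G$ and the finitely many choices made below.

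**Lemma 4.2.** *There are positive integers $m_e=m_{\bar e}$ and rational linear functionals $\xi_e$ on $V_{e^-}$ such that the vectors $y_e=m_ez_e$ satisfy the following.*

- $\xi_e(y_e)=1$.
- *If $f^-=e^-$, then either $y_f=\pm y_e$, or $y_f$ is independent of $y_e$ and $|\xi_e(y_f)|<1$.*

*Proof.* Consider the equivalence relation on edges generated by $e\sim\bar e$, and by $e\sim f$ when $e^-=f^-$ and $z_e,z_f$ are parallel. Within a class, the numbers $\|z_e\|$ are rational multiples of one another, so they have a common multiple $D>0$. For a large number $T$, choose the $m_e$ so that $\|y_e\|=D\lceil T/D\rceil$ throughout the class. Parallel vectors $y_e,y_f$ at a vertex then agree up to sign. All ratios $\|y_f\|/\|y_e\|$ tend to $1$ as $T\to\infty$.

Let $\zeta_e$ be a functional of norm one with $\zeta_e(z_e)=\|z_e\|$. Strict convexity gives $|\zeta_e(z_f)|<\|z_f\|$ when $z_f$ is not parallel to $z_e$. So for large $T$, the functional $\zeta_e/\|y_e\|$ satisfies the required inequalities. Perturb it to a rational functional, keeping the value $1$ at $y_e$. ∎

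### Normal forms

Fix a vertex $v_0$. Let $Z$ be the set of elements starting at $v_0$ in the fundamental groupoid of the graph of groups. The group $G$ consists of those that also end at $v_0$. Elements of $Z$ are represented by expressions

$$a_0e_1a_1\cdots e_na_n,$$

where $e_1\cdots e_n$ is a path from $v_0$ and each $a_i$ lies in the appropriate vertex group. The expression is *reduced* if there is no $i$ with $e_{i+1}=\bar e_i$ and $a_i\in\mathbb Zz_{\bar e_i}$.

By the normal form theorem [Se, I.5], every element has a reduced expression. Two reduced expressions represent the same element exactly when they have the same edges and differ by *slides*

$$(a_{i-1},a_i)\longmapsto(a_{i-1}+kz_{e_i},\ a_i-kz_{\bar e_i}),\qquad k\in\mathbb Z .$$

Call this slide at $e_i$ *long* if $m_{e_i}$ divides $k$.

Introduce a formal edge $e_0=*$ ending at $v_0$, and put $y_{\bar *}=0$. For each pair $(e,f)$ with $e^+=f^-$, choose a finite-index subgroup $\Lambda\le A_{f^-}$ that contains $y_{\bar e}$ and satisfies $\Lambda\cap\mathbb Zz_f=\mathbb Zy_f$. If $y_f$ and $y_{\bar e}$ are independent, the subgroup they generate will do. Otherwise use $y_f$ and any independent lattice vector.

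The group $\mathbb Zz_f/\mathbb Zy_f$ acts freely on $A_{f^-}/\Lambda$. Let $C_{e,f}\subset A_{f^-}$ be the preimage of a set of orbit representatives. It is invariant under translation by $y_{\bar e}$ and $y_f$. For every $a\in A_{f^-}$, there is exactly one $k$ modulo $m_f$ with $a+kz_f\in C_{e,f}$.

For $e\ne*$ put

$$T_e=\{a\in A_{e^+}:0\le\xi_{\bar e}(a)<1\}.$$

This is a transversal for $\mathbb Zy_{\bar e}$. Put $T_*=A_{v_0}$. A reduced expression is *normal* if

- (N1) $a_i\in C_{e_i,e_{i+1}}$ for $0\le i<n$, and
- (N2) $a_i\in T_{e_i}$ for $1\le i\le n$.

Every element of $Z$ has a unique normal expression. For existence, slides at $e_1,\dots,e_n$, in that order, achieve (N1). Long slides preserve (N1), and long slides at $e_n,\dots,e_1$ then achieve (N2). For uniqueness, suppose two normal expressions differ by slides with parameters $k_1,\dots,k_n$. By (N1) and upward induction, all these slides are long. By (N2) and downward induction, all $k_i$ vanish.

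### The language

For $e\ne*$, let $g_e$ generate the infinite cyclic group $A_{e^+}\cap\ker\xi_{\bar e}$. There is a finite set $\Omega_e$ such that each $a\in T_e$ is uniquely $jg_e+r$ with $j\in\mathbb Z$ and $r\in\Omega_e$. Spell $a$ by the word $U_e(a)=g_e^{\,j}r$, of length $|j|+1$. For $e=*$, fix a basis $\alpha,\beta$ of $A_{v_0}$ and put $U_*(i\alpha+j\beta)=\alpha^i\beta^j$.

Our finite alphabet consists of these letters, the edges, an identity letter at each vertex, and all inverses. It makes $Z$ the vertex set of a connected graph. Call two words *close* if their lengths differ by a bounded amount and the paths they label synchronously fellow travel with a bounded constant. If $a,a'\in T_e$ differ by a bounded vector, then $U_e(a)$ and $U_e(a')$ are close in $A_{e^+}$.

For a pair $(e,f)$ with $e\ne*$, let $\approx$ be the equivalence relation on $T_e$ generated by

$$a\approx a\pm y_f\pm y_{\bar e}\qquad\text{whenever both sides lie in }T_e,$$

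with independent signs.

*The equivalence classes have bounded diameter.* To see this, put $\lambda=\xi_{\bar e}(y_f)$. The values of $\xi_{\bar e}$ on two elements of $T_e$ differ by less than $1$. So an elementary move requires $\lambda\ne0$, and it adds $\pm h$, where

$$h=y_f-\operatorname{sgn}(\lambda)\,y_{\bar e}.$$

If $y_f=\pm y_{\bar e}$, then $h=0$. Otherwise $|\xi_{\bar e}(h)|=1-|\lambda|>0$ by Lemma 4.2. In that case $a$ and $a+jh$ can both lie in $T_e$ only for bounded $j$.

Let $U_{e,f}(a)$ be $U_e(a)$ followed by enough identity letters to make its length

$$\max\{|U_e(a')|:a'\approx a\}.$$

The amount of padding is bounded. The relation $\approx$ is invariant under translation by $g_e$. Hence, for $a=jg_e+r$ with $|j|$ large, the padding depends only on $r$ and the sign of $j$. Put $U_{*,f}=U_*$.

For $x\in Z$ with normal expression $a_0e_1\cdots e_na_n$, define

$$W(x)=U_{e_0,e_1}(a_0)\,e_1\,U_{e_1,e_2}(a_1)\,e_2\cdots e_n\,U_{e_n}(a_n).$$

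For each pair $(e,f)$, the permitted blocks $U_{e,f}(a)$ form a regular language: (N1) is a congruence condition, reducedness excludes finitely many elements of $T_e$, and the padding is eventually constant as just described. The final blocks also form regular languages. Concatenating along paths in the finite graph $\Gamma$ shows that $\{W(x):x\in G\}$ is regular.

### Fellow travelling

**Lemma 4.3.** *Suppose the normal expression of $x$ has $n\ge1$ and $a_n=0$, and let $x'=x\cdot(\pm y_{\bar e_n})$. Then the normal expression of $x'$ has the same edges and last entry $0$, and $W(x)$ is close to $W(x')$.*

*Proof.* Set $c_n=\pm1$ according to the sign, and normalise by long slides from right to left. This gives $a_n'=0$ and

$$a_i'=a_i+c_{i+1}y_{e_{i+1}}-c_iy_{\bar e_i}\qquad(0\le i<n),$$

where $c_0=0$ and $c_i=\lfloor\xi_{\bar e_i}(a_i+c_{i+1}y_{e_{i+1}})\rfloor$ for $0<i<n$. By Lemma 4.2 and downward induction, $c_i\in\{-1,0,1\}$. Moreover, $c_{i+1}=0$ implies $c_i=0$.

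Let $j$ be the largest index with $c_j=0$. The blocks before the $j$th are unchanged. The length of the $j$th block changes by a bounded amount. For $j<i<n$ we have $a_i'\approx a_i$, so the $i$th blocks have exactly the same length. Therefore corresponding blocks start at boundedly different times.

The $i$th blocks start at points of $Z$ differing by $c_iy_{\bar e_i}$, and $a_i'-a_i$ is bounded. Since the vertex groups are abelian, corresponding blocks fellow travel. ∎

*Proof of Proposition 4.1.* Let $x'=xs$ for a letter $s$, and let $a_0e_1\cdots e_na_n$ be the normal expression of $x$. We show that $W(x)$ and $W(x')$ are close.

If $s$ lies in a vertex group, add it to $a_n$. If $s$ is an edge $f$, we may assume, after interchanging $x$ and $x'$ if necessary, that appending $f\,0$ gives a reduced expression. One slide at $f$, with $-m_f<k\le0$, then gives (N1) at index $n$ and (N2) at index $n+1$. In either case $a_n$ has changed by a bounded vector. This settles the case $n=0$.

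If $n\ge1$, a bounded long slide at $e_n$ restores (N2) at index $n$. Put $\hat x=a_0e_1\cdots a_{n-1}e_n0$. The normal expression of $x'$ is obtained from that of $\hat x\cdot(cy_{\bar e_n})$, for a bounded integer $c$, by replacing the final $0$ with $a_n'$ or with $a_n'fa_{n+1}'$. Here $a_n'-a_n$ and $a'_{n+1}$ are bounded. Applying Lemma 4.3 $|c|$ times, and then comparing the last blocks, shows that $W(x)$ and $W(x')$ are close.

Collapsing a maximal tree of $\Gamma$ gives a homomorphism from the groupoid to $G$ that is the identity on $G$. It sends our alphabet to a finite generating set and is Lipschitz on $Z$. Adjacent elements of $G$ are at bounded distance in $Z$. So $\{W(x):x\in G\}$ is a regular language that maps onto $G$ and has the synchronous fellow traveller property. Hence $G$ is automatic [ECHLPT, Theorem 2.3.5]. ∎

## 5. Compatible norms produce a quasi-geodesic combing

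**Proposition 5.1.** *If $G$ has compatible norms, then $G$ has a quasi-geodesic combing.*

Our path from $x$ to $o$ will pass through the intersection points of successive attaching lines, except in at most one plane at each scale of distance from $x$. We then synchronise the paths by reparametrising them. The general idea of synchronising by reparametrisation appears in [Br]; our reparametrisation is bi-Lipschitz. In this section $C$ denotes constants depending only on $X$.

### The paths

Let $x$ lie in a plane. Let $P_0\ni o,\ P_1,\dots,P_n\ni x$ be the planes along the geodesic in the Bass–Serre tree. For $i\ge1$, let $L_i\subset P_i$ be the attaching line leading to $P_{i-1}$, and write $\pi_i=\pi_{L_i}$. For $i<n$, let $M_i\subset P_i$ be the attaching line leading to $P_{i+1}$. Put $L_0=\{o\}$ and

$$D_i=d(x,P_i),\qquad E_i=d(x,L_i).$$

Thus $D_n=0$, $D_i\le E_i$, and $D_{i-1}=E_i+1$.

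Call an index $0<i<n$ *parallel* if $L_i$ and $M_i$ are parallel or equal, and *transverse* otherwise. For transverse $i$, put

$$c_i=L_i\cap M_i,\qquad b_i=\pi_i(r_{P_i}(x)).$$

By (1), $d(x,b_i)\le2E_i$. A geodesic from $x$ to $L_i$ meets $M_i$, so (2) gives $d(x,c_i)\le BE_i$. Therefore $d(b_i,c_i)\le2BE_i$, and the segment $[b_i,c_i]$ lies within $3BE_i$ of $x$.

Put $Q=24B^2$. Define points $u_i\in P_i$ and $w_i\in L_i$ for $i=n,\dots,0$ as follows. Let $u_n=x$. For $i<n$, let $u_i\in M_i$ be the point joined to $w_{i+1}$ by a rung. Let $w_0=o$. For $i>0$:

- if $i=n$ or $i$ is parallel, let $w_i=\pi_i(u_i)$;
- if $i$ is transverse, let $w_i$ be the point nearest to $c_i$ in the interval $\{w\in L_i:d(w,b_i)\le QD_i\}$.

Let $\gamma_x$ be the path from $x$ to $o$ formed by the straight segments $S_i=[u_i,w_i]$ and the rungs between them. Call a transverse index *large* if $E_i>12BD_i$. If a transverse index $i$ is not large, then $w_i=c_i$.

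We have $d(x,u_i)\le3BD_i$ and $d(x,w_i)\le3BE_i$, by downward induction on $i$. The first inequality follows from the second at index $i+1$. The second is immediate for $i=0$ and $i=n$. For transverse $i$ it holds because $w_i\in[b_i,c_i]$. For parallel $i$, put $h=d(L_i,M_i)$; then $d(u_i,w_i)\le2h$ and $E_i\ge D_i+h$, which gives the inequality.

It follows that

$$\gamma_x[x,u_i]\text{ lies within }6BD_i\text{ of }x,\qquad \gamma_x[x,w_i]\text{ lies within }6BE_i\text{ of }x.\tag{7}$$

In particular,

$$d(y,L_i)\ge E_i/2\qquad\text{if $i$ is large and }y\in\gamma_x[x,u_i].\tag{8}$$

**Lemma 5.2.** *The paths $\gamma_x$, parametrised by arclength, are uniform quasi-geodesics.*

*Proof.* We first show that for $y\in S_k$ and $1\le i\le k$,

$$\operatorname{length}\gamma_x[y,w_i]\le C\,d(y,L_i).\tag{9}$$

Suppose $i=k$. Since $S_k$ is straight and ends on $L_k$, it suffices to take $y=u_k$. If $k=n$ or $k$ is parallel, use (1). If $k$ is transverse and not large, use (2). If $k$ is large, use $d(u_k,w_k)\le6BE_k$ and (8).

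In general, put $\Delta=d(y,L_i)$. A shortest path from $y$ to $L_i$ passes in order through points $\tilde w_k,\tilde u_{k-1},\tilde w_{k-1},\dots,\tilde w_i$, with $\tilde u_j\in M_j$ and $\tilde w_j\in L_j$. Put $\epsilon_j=d(w_j,\tilde w_j)$. For $i\le j<k$, put

$$\eta_j=d(\tilde w_{j+1},\tilde u_j)+d(\tilde u_j,\tilde w_j)\ge1,\qquad\lambda_j=\operatorname{length}\gamma_x[w_{j+1},w_j].$$

Then $\sum\eta_j\le\Delta$, and the case already treated gives $\epsilon_k\le C\Delta$. By (1), (2) and the triangle inequality,

$$\begin{aligned}
j\text{ parallel:}&\qquad\lambda_j\le2\eta_j,&&\epsilon_j\le\epsilon_{j+1}+3\eta_j;\\
j\text{ transverse:}&\qquad\lambda_j\le\epsilon_{j+1}+\epsilon_j+3\eta_j,&&\epsilon_j\le B\eta_j+d(w_j,c_j).
\end{aligned}$$

For transverse $j$, let $j'>j$ be the least index that is transverse or equal to $k$. Then $\epsilon_{j+1}\le\epsilon_{j'}+3\sum_{j<l<j'}\eta_l$. Distinct $j$ give distinct $j'$ and disjoint ranges of summation. Adding these estimates gives

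$$\operatorname{length}\gamma_x[y,w_i]\le C\Delta+C\sum_{\substack{i\le j<k\\ j\text{ large}}}d(w_j,c_j).$$

Each term of the last sum is at most $2BE_j$. The numbers $E_j$ at least double from one large index to the next along $\gamma_x$. By (8), those in the sum are at most $2\Delta$. This proves (9).

Now let $y\in S_k$ and $y'\in S_i$ with $i<k$. We have $d(y,y')\ge d(y,L_{i+1})+1$, so (9) bounds the length of $\gamma_x[y,u_i]$ by $Cd(y,y')$. The remaining segment has length $d(u_i,y')\le d(u_i,y)+d(y,y')$. Thus $\gamma_x[y,y']$ has length at most $Cd(y,y')$. Subpaths of a single $S_i$ are geodesics, and allowing endpoints on rungs costs only an additive constant. ∎

### Synchronisation

With $\gamma_x$ parametrised by arclength, define

$$\Theta_x(s)=1+\int_0^s\big(1+d(x,\gamma_x(t))\big)\,dt,\qquad\theta_x(s)=\sqrt{\Theta_x(s)}-1 .$$

By Lemma 5.2, the integrand is comparable to $1+t$. So $\Theta_x(s)$ is comparable to $(1+s)^2$, and $\theta_x'$ lies between two positive constants independent of $x$.

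Call $x,x'$ *neighbours* if either they lie in one plane and $d(x,x')\le1$, or $x\in P_n$ and $x'\in P_{n+1}$ are the ends of a rung. In the second case, $\gamma_{x'}$ starts with that rung and $u_n'=x$. Primes denote the objects associated with $x'$.

Match $S_i$ with $S_i'$ for $i\le n$, and match the corresponding rungs, by parametrising each piece at constant speed on $[0,1]$.

**Lemma 5.3.** *Let $x,x'$ be neighbours. Matched points $\gamma_x(s)$ and $\gamma_{x'}(s')$ are at distance at most $Q+1$, and $|\theta_x(s)-\theta_{x'}(s')|\le C$.*

*Proof.* For the first assertion it suffices to show $d(w_i,w_i')\le Q+1$ for every $i\le n$. This is trivial for $i=0$.

Consider $i=n>0$. If $x,x'$ lie in one plane, the distance is at most $1$. In the rung case, either $n$ is parallel for $x'$ and $w_n'=w_n$, or it is transverse for $x'$, with $b_n'=w_n$ and $D_n'=1$. The bound holds in each case.

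For transverse $i<n$, we have $d(b_i,b_i')\le1$ and $|D_i-D_i'|\le1$. So the endpoints of the interval defining $w_i$ move by at most $Q+1$, and hence so does $w_i$. A parallel index inherits the bound from index $i+1$.

We next determine which matched pieces can have different lengths. Call a transverse index $i<n$ *doubling* if $E_i>2D_i$. If it is not doubling, then

$$E_i'\le2D_i+1\le2D_i'+3\le5D_i',$$

so it is large for neither point, and $w_i=w_i'=c_i$. For parallel $i$, the segments $S_i,S_i'$ are translates of each other, and they coincide if $w_{i+1}=w'_{i+1}$.

Thus $S_i$ and $S_i'$ have equal length unless $i\in J\cup\{0,n\}$. Here $J$ consists of the doubling indices, together with the first transverse index met after $n$ and the first met after each doubling index.

List $J$ as $j_1,j_2,\dots$ in the order met along $\gamma_x$. Of any two consecutive terms, one is doubling. Hence

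$$E_{j_{m+2}}\ge2E_{j_m}\ge2.\tag{10}$$

By Lemma 5.2 and the first assertion, $1+s$ and $1+s'$ are comparable. We compare $\Theta_x(s)$ and $\Theta_{x'}(s')$ piece by piece, allowing the last piece to be partial. Suppose two matched pieces have lengths $l,l'$, and the integrands have averages $\mu,\mu'$ on them. Then $|\mu-\mu'|\le Q+2$, so

$$|l\mu-l'\mu'|\le(Q+2)\,l'+|l-l'|\,\mu .$$

The first terms sum to at most $(Q+2)s'$.

The second term vanishes unless the piece belongs to some $S_i$ with $i\in J\cup\{0,n\}$, and $|l-l'|\le2(Q+1)$ always holds. If $S_i$ is traversed completely, then $E_i\le s$, and (7) gives $\mu\le1+6BE_i$. By (10), these pieces contribute at most $C(1+s)$ in total. On a partial last piece, $\mu\le1+s$. An unmatched initial rung contributes at most $2$.

Therefore $|\Theta_x(s)-\Theta_{x'}(s')|\le C(1+s)$. Dividing by $\sqrt{\Theta_x(s)}+\sqrt{\Theta_{x'}(s')}$ proves the second assertion. ∎

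*Proof of Proposition 5.1.* Reparametrise $\gamma_x$ by $\theta_x$. The resulting paths are uniformly Lipschitz, uniform quasi-geodesics. By Lemma 5.3, the paths of neighbours synchronously fellow travel, and their total durations differ by a bounded amount. So the reversed paths, which start at $o$ and remain at their endpoints on arrival, also synchronously fellow travel.

Any two points $x,x'$ lying in planes are joined by a chain of at most $C(d(x,x')+1)$ steps between neighbours. The union of the planes is coarsely dense in $X$, and $X$ is quasi-isometric to $G$. Transporting the paths to $G$ gives the required combing. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** We begin with part 2. Compatible norms give a quasi-geodesic combing by Proposition 5.1, and such a combing gives a quadratic isoperimetric inequality.

Suppose $G$ satisfies a quadratic isoperimetric inequality. By the theorem of Munro and Petyt quoted in the introduction, no element of $G$ is distorted. So the stable word length $\tau(g)=\lim|g^k|/k$ is positive on every $z_e$. This function is conjugacy invariant, homogeneous, and subadditive on commuting elements. It therefore extends to compatible seminorms $\tau_v$ on the spaces $V_v$.

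Choose auxiliary norms $|\cdot|_v$. For small $\varepsilon>0$, the norms $\max(\tau_v,\varepsilon|\cdot|_v)$ agree with $\tau_v$ on all edge vectors, so they are compatible. This proves part 2.

For part 1, suppose $G$ is quasi-isometric to an automatic group. Then it satisfies a quadratic isoperimetric inequality, so it has compatible norms. Proposition 3.1 gives strictly convex ones. Proposition 4.1 shows that strictly convex norms imply automaticity, and the remaining implication is trivial. ∎

**Proof of Theorem A.** This proof does not use [MP]. The group $G_{p,q}$ is tubular with one vertex, and its two edges identify $(q,0)$ with $(p,1)$ and with $(p,-1)$. It has index two in $R_{p,q}$ [GW, Theorem 2]. Automaticity passes to finite-index overgroups [ECHLPT, Theorem 4.1.4].

If $p<q$, the Euclidean norm $\|(\alpha,\beta)\|=\sqrt{\alpha^2+(q^2-p^2)\beta^2}$ is compatible. So $R_{p,q}$ is automatic by Proposition 4.1.

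If $p>q$, the Dehn function is superquadratic [BB, GW]. So there is no quasi-geodesic combing and no automatic structure.

If $p=q$, the norm $\max(|\alpha|,|\beta|)$ is compatible. So $R_{p,p}$ has a quasi-geodesic combing by Proposition 5.1. Its Dehn function is at most quadratic, and it is exactly quadratic because the group contains $\mathbb Z^2$ and so is not hyperbolic.

The vector $(p,0)$ is the midpoint of $(p,1)$ and $(p,-1)$, so no compatible norm is strictly convex. By Proposition 3.1, $R_{p,p}$ is not quasi-isometric to an automatic group. Nor is it CAT(0), since by the flat torus theorem [BH, II.7.1] translation lengths would give a compatible Euclidean norm.

Every nontrivial element of $G_{p,p}$ either acts hyperbolically on the Bass–Serre tree or translates an isometrically embedded plane of $X$. Thus every infinite-order element of $R_{p,p}$ has positive stable length. Its $m$th and $n$th powers can therefore be conjugate only if $|m|=|n|$. This excludes $BS(m,n)$ with $m\ne\pm n$.

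Finally, substituting $x=a$ and $y=ab$ exhibits $R_{p,p}$ as an HNN extension of the Klein bottle group:

$$R_{p,p}=\langle a,b,t\mid a^{-1}ba=b^{-1},\ t^{-1}a^{2p}t=a^{2p}b\rangle .$$

Consider the kernel of the map to $\mathbb Z$ given by $a\mapsto1$ and $b,t\mapsto0$. It acts on the Bass–Serre tree of this splitting with trivial edge stabilisers and infinite cyclic vertex stabilisers. There is one orbit of vertices and there are $2p$ orbits of edges. So the kernel is free of rank $2p+1$. ∎

**Proof of Corollary C.** If a tubular group acts geometrically on a CAT(0) space, the flat torus theorem shows that translation lengths define compatible Euclidean norms. These are strictly convex, so the group is automatic. Quasi-isometry invariance is part of Theorem B(1).

For decidability, we claim that compatible strictly convex norms exist if and only if there are numbers $\omega_e=\omega_{\bar e}>0$ satisfying the following conditions at every vertex:

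- if $z_e=\lambda z_f$, then $\omega_e=|\lambda|\omega_f$;
- if $z_e=\lambda z_f+\mu z_g$ and the three vectors are pairwise non-parallel, then $\omega_e<|\lambda|\omega_f+|\mu|\omega_g$.

Necessity follows by taking $\omega_e=\|z_e\|$. For sufficiency, if all edge vectors at a vertex are parallel, use a suitably scaled Euclidean norm there. Otherwise, the conditions say that all the points $\pm z_e/\omega_e$ are vertices of their convex hull. Replace the sides of this polygon, symmetrically, by circular arcs that bulge outwards sufficiently little. The result is the unit sphere of a strictly convex norm with $\|z_e\|=\omega_e$.

The conditions form a finite system of linear equations and strict inequalities with rational coefficients, whose solvability is decidable. ∎

## References

[BB] N. Brady and M. R. Bridson, *There is only one gap in the isoperimetric spectrum*, Geom. Funct. Anal. 10 (2000).

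[BGSS] G. Baumslag, S. M. Gersten, M. Shapiro and H. Short, *Automatic groups and amalgams*, J. Pure Appl. Algebra 76 (1991).

[BH] M. R. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[Br] M. R. Bridson, *Combings of groups and the grammar of reparameterization*, Comment. Math. Helv. 78 (2003), 752–771.

[Com] *Commutator relators of one-relator groups do not force Hopficity, residual finiteness, or automaticity*, arXiv:2607.21493 (2026).

[E1] M. Elder, *A non-Hopfian almost convex group*, arXiv:math/0611874.

[E2] M. Elder, *Patterns theory and geodesic automatic structure for a class of groups*, arXiv:math/0611876.

[ECHLPT] D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson and W. P. Thurston, *Word Processing in Groups*, Jones and Bartlett, 1992.

[Ge] S. M. Gersten, *The automorphism group of a free group is not a CAT(0) group*, Proc. Amer. Math. Soc. 121 (1994).

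[GW] G. Gardam and D. J. Woodhouse, *The geometry of one-relator groups satisfying a polynomial isoperimetric inequality*, Proc. Amer. Math. Soc. 147 (2019); arXiv:1711.08755.

[La] T. J. Laakso, *Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\mathbb R^n$*, Bull. London Math. Soc. 34 (2002).

[MP] Z. Munro and H. Petyt, *Coarse obstructions to cocompact cubulation*, arXiv:2407.09275.

[MUW] A. Myasnikov, A. Ushakov and D. W. Won, *The word problem in the Baumslag group with a non-elementary Dehn function is polynomial time decidable*, J. Algebra 345 (2011).

[Se] J.-P. Serre, *Trees*, Springer, 1980.

[Wi] D. T. Wise, *A non-Hopfian automatic group*, J. Algebra 180 (1996).
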